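\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\large\bf Failure of asymptotic completeness\\ for some defocusing long range Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Hartree equation with a positive kernel $W$ which is homogeneous of degree $-\gamma$ and smooth away from the origin. For the Coulomb kernel in three dimensions, all solutions of finite energy and variance are known to behave as modified free waves. We show that positivity of the kernel no longer ensures this behaviour for any $\gamma<1$. For every dimension $n\ge4$, every $0<\gamma<1$ and every $\varepsilon>0$, we construct a kernel with $|x|^{-\gamma}\le W\le(1+\varepsilon)|x|^{-\gamma}$ and a solution with Schwartz initial data which is asymptotically orthogonal to all modified free waves, whatever their phases. Its entire mass binds itself to an expanding closed curve. The exponent $\gamma=1$ is the exact threshold for concentration on a null set of velocities. The case $W=|x|^{-\gamma}$ itself is not decided.
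\end{abstract}

\noindent 2020 MSC: Primary 35P25. Secondary 35B40, 35Q40, 35Q55.

\noindent Key words: Long range scattering, asymptotic completeness, Hartree equation.

\section{Introduction}

This paper addresses the problem of asymptotic completeness for the Hartree equation
\begin{equation}\label{H}
i\partial_tu=-\tfrac12\Delta u+(W\star|u|^2)u
\end{equation}
in $\R\times\R^n$, $n\ge2$. Here $W$ is a \emph{kernel of order $\gamma$}, by which we mean a real even function, smooth in $\R^n\setminus\{0\}$ and homogeneous of degree $-\gamma$. The equation is of long range for $0<\gamma\le1$, and we call it defocusing if $W>0$.

Long range scattering theory compares the solutions of (\ref{H}) with modified free waves
\begin{equation}\label{mfw}
t^{-n/2}\exp\big(i|x|^2/2t+i\varphi(t,x/t)\big)f(x/t),\qquad f\in L^2,\quad\varphi\text{ real}.
\end{equation}
Its first problem is to construct a solution with prescribed $f$, which defines the modified wave operator. For $W=\pm|x|^{-\gamma}$ this was done by Ginibre and Velo \cite{GV00} for all $0<\gamma\le1$ and for $f$ of arbitrary size. The loss of regularity in that construction was removed by Nakanishi \cite{Na} for $\gamma>1/2$, and by Ginibre and Velo \cite{GV13} down to $\gamma>1/3$.

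The second problem, asymptotic completeness, is to decide whether every solution behaves as in (\ref{mfw}). For small data there are positive answers; see \cite{HN,Na} for $\gamma>1/2$ and \cite{HX} for $\gamma\le1/2$, $n=3$. For large data the natural setting is the defocusing equation in
$\Sigma=\{u\in H^1:xu\in L^2\}$.
There are then no bound states, and the pseudoconformal law forces the potential energy to decay at the free rate $t^{-\gamma}$. Scattering in $L^2$ for all data in $\Sigma$ was proved by Hayashi and Tsutsumi \cite{HT} in the short range case, and modified scattering was recently proved by Xie \cite{X} for $W=|x|^{-1}$, $n=3$. To our knowledge the question has not been settled for any positive kernel of order $\gamma<1$.

We show that the answer is negative in general, for every $0<\gamma<1$ and $n\ge4$. The mechanism is as follows. Let $R_\theta=\exp(\theta B)$ be a $2\pi$-periodic group of rotations and let $y_0$ satisfy $R_\theta y_0\ne y_0$ for $0<\theta<2\pi$. Let $\Gamma$ be the orbit of $y_0$ and let $T=By_0$. Up to a constant, two nearby filaments parallel to $T$ interact through
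\begin{equation}\label{w}
w(\eta)=\frac1{2\pi}\int_\R\big(W(\eta+\theta T)-W(\theta T)\big)\,d\theta,\qquad\eta\in T^\perp .
\end{equation}
For $\gamma<1$ this function is finite, even and homogeneous of degree $1-\gamma$. A narrow dip of $W$ in the direction $T$, however shallow, can make it positive and therefore confining. A filament of length $t$ and width $\Lambda$ then has transverse energy of order $\Lambda^{-2}+t^{-1}\Lambda^{1-\gamma}$, which is least for $\Lambda\sim t^{1/(3-\gamma)}$. Since $\Lambda^2\ll t$, the filament can follow its transverse ground state adiabatically for all time.

We carry out this construction under the following assumptions.
\begin{itemize}
\item[(H1)] $W\circ R_\theta=W$ for all $\theta$.
\item[(H2)] The function $P(y)=(2\pi)^{-1}\int_0^{2\pi}W(y-R_\theta y)\,d\theta$, which is smooth near $y_0$, satisfies $\nabla P(y_0)=-2\nu y_0$ for some $\nu\in\R$.
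\item[(H3)] The function $w$ is positive away from $0$ and has a stable profile in the sense of Definition \ref{def}.
\end{itemize}

The parametrization of $u$ adapted to this situation is the following. We put
\[
a=1-\gamma,\qquad m=n-1,\qquad p=(1+a)/a>2 .
\]
For large $t$ let $A(t)\sim t$ solve $\dot A^2=1-2\nu\gamma^{-1}A^{-\gamma}$, so that $\ddot A=\nu A^{-1-\gamma}$. We define a width $b$ and a new time $s$ by
\[
b=A^{-(1+a)/(2+a)},\qquad ds=(Ab)^{-2}dt .
\]
Then $s$ is of order $t^{a/(2+a)}$ and $b$ is of order $s^{-p}$. Primes on functions of $s$ denote derivatives. We write
\begin{equation}\label{lens}
u(t,x)=A^{-n/2}\exp\big(i\dot A|x|^2/2A+i\vartheta(s)\big)\,v(s,x/A)
\end{equation}
and we introduce the symmetric kernel
\begin{equation}\label{Phi}
\Phi(y,\tilde y)=\frac1{2\pi}\int_0^{2\pi}W(y-R_\theta\tilde y)\,d\theta+\frac\nu2\big(|y|^2+|\tilde y|^2\big)-\Phi_0,
\end{equation}
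where $\Phi_0=P(y_0)+\nu|y_0|^2$. We put $\Phi[\rho]=\int\Phi(\cdot,\tilde y)\rho(\tilde y)\,d\tilde y$. Let $\tilde\mu(s)$ be any smooth real function. If $v$ is invariant under $R_\theta$ and has unit $L^2$ norm, and if
\begin{equation}\label{phase}
\vartheta'=b^{-a}\Big(\frac\nu2\int|y|^2|v|^2dy-\Phi_0\Big)-\tilde\mu,
\end{equation}
then (\ref{H}) is equivalent to
\begin{equation}\label{V}
i\partial_sv=-\tfrac12b^2\Delta v+b^{-a}\Phi[|v|^2]v-\tilde\mu v .
\end{equation}

We first solve (\ref{V}) to all orders in $1/s$. We then show that the linearized flow grows at most polynomially, which yields an exact solution. Finally we construct positive kernels satisfying (H1)--(H3). The outcome is the following result, where $\hat u$ is the Fourier transform in space.

\begin{proposition}\label{main}
Let $n\ge4$, $0<\gamma<1$ and $\varepsilon>0$. There exist a kernel $W$ of order $\gamma$ with
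\begin{equation}\label{close}
|x|^{-\gamma}\le W(x)\le(1+\varepsilon)|x|^{-\gamma},
\end{equation}
a smooth closed curve $\Gamma$, and a solution $u\in\mathcal C(\R,\cS(\R^n))$ of (\ref{H}) of unit $L^2$ norm, with the following properties as $t\to+\infty$.

(1) The densities $t^n|u(t,ty)|^2$ and $|\hat u(t,y)|^2$ converge weakly to the normalized arc length measure of $\Gamma$.

(2) For every $f\in L^2$ and every real measurable function $\varphi$,
\[
\int\bar u(t,x)\,e^{i\varphi(t,x)}\,t^{-n/2}f(x/t)\,dx\to0,\qquad
\int\overline{\hat u(t,y)}\,e^{i\varphi(t,y)}f(y)\,dy\to0 .
\]

(3) The quantity $t^{1/2+(n-1)/(6-2\gamma)}\|u(t)\|_\infty$ has a finite positive limit.
\end{proposition}

By part (2), $u$ lies outside the range of any modified wave operator, however the phase is chosen. By part (3), the free decay rate $t^{-n/2}$ fails by a power. The restriction $\gamma<1$ is sharp.

\begin{proposition}\label{sharp}
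Let $W\ge0$ be a kernel of order $\gamma$ with $1\le\gamma<2$, and let $u$ solve (\ref{H}) with data in $\Sigma$. Then the densities $t^n|u(t,ty)|^2$, $t\ge1$, are uniformly integrable. In particular their weak limit points are absolutely continuous.
\end{proposition}

Proposition \ref{sharp} is included only for comparison. Its proof is the entropy estimate used in \cite{X}.

\begin{remark}
The functions $\lambda^{(n+2-\gamma)/2}u(\lambda^2t,\lambda x)$ also solve (\ref{H}). As $\lambda\to0$, their data tend to zero in every $H^k$ and in $\la x\ra^{-\rho}L^2$ for $0\le\rho<1-\gamma/2$. Thus completeness fails even for small data when the weight is below the critical value $1-\gamma/2$ that appears in \cite{Na,GV13}.
\end{remark}

\begin{remark}
We do not decide completeness for $W=|x|^{-\gamma}$, for which $w<0$. Our kernels are anisotropic, and they are close to $|x|^{-\gamma}$ in the sense of (\ref{close}) but not in their derivatives. Proposition \ref{main} shows that a proof of completeness for $n\ge4$ cannot rest only on the homogeneity, smoothness and size of $W$. The restriction $n\ge4$ comes from (H1). In lower dimension $\Gamma$ is a circle, $W$ is radial in its plane, and $w$ cannot be positive if $W$ is.
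\end{remark}

The closest antecedents are Yafaev's additional scattering channels for linear Schr\"odinger operators \cite{Y}, in which a particle escapes in one direction while an external potential binds it in the others. Here the binding is produced by the defocusing nonlinearity itself. A static counterpart is the collapse onto segments of minimizers of anisotropic interaction energies \cite{MRS,CS}. Rescalings such as (\ref{lens}) are used in \cite{DR}. Solving backwards from an accurate approximate solution follows \cite{Me,KMR,MeRS}, and our treatment of the zero modes follows \cite{We}.

Section 2 contains the notation and the properties of the transverse problem and of $\Phi$. The approximate solution is built in Section 3. The linearized equation is studied in Section 4 and the nonlinear one in Section 5. In Section 6 we construct the kernels and prove Propositions \ref{main} and \ref{sharp}.

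\section{Notation and preliminary estimates}

We write $\|\cdot\|$ for the $L^2$ norm and $\la f,g\ra=\Re\int\bar fg$. We identify $T^\perp$ with $\R^m$. The word invariant refers to the group $R_\theta$. Except in the proof of Proposition \ref{sharp}, $0<\gamma<1$.

The equation (\ref{H}) is globally well posed in $H^1$ and in $\Sigma$, with conservation of the $L^2$ norm \cite{Ca}. Hardy's inequality gives
\begin{equation}\label{hardy}
\|W\star(fg)\|_\infty\le C\|f\|_{H^1}\|g\| ,
\end{equation}
and therefore, by the Leibniz rule,
\begin{equation}\label{tame}
\|W\star(fg)\|_{W^{k-1,\infty}}\le C\|f\|_{H^{k-1}}\|g\|_{H^{k-1}},\quad
\|W\star|f|^2\|_{W^{k,\infty}}\le C\|f\|_{H^{k-1}}\|f\|_{H^k}
\end{equation}
for $k\ge2$. By the usual energy estimates, the flow thus preserves $\cS$. Under (H1) it also preserves invariance.

We call a function $w$ on $\R^m$ \emph{admissible} if it is continuous, even, homogeneous of degree $a$ and positive away from $0$. The space $Y=\{f\in H^1(\R^m):|\zeta|^{a/2}f\in L^2\}$ is compactly embedded in $L^2$. For real $Q\in Y$ and $\mu_0\in\R$ we put
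\[
L_-=-\tfrac12\Delta+w\star Q^2-\mu_0,\qquad L_+f=L_-f+2\big(w\star(Qf)\big)Q,
\]
and $Lf=L_+\Re f+iL_-\Im f$.

\begin{definition}\label{def}
A \emph{profile} for an admissible $w$ is an even positive $Q\in Y$ with $\|Q\|=1$ and $L_-Q=0$ for some $\mu_0$. It is \emph{stable} if $\la L_+f,f\ra\ge0$ for all real $f\in Y$ orthogonal to $Q$, with equality only on the span of the $\partial_jQ$.
\end{definition}

The function $w\star Q^2$ is comparable to $|\zeta|^a$ at infinity. Weighted energy estimates and elliptic regularity therefore show that every profile is in $\cS$, and that $f\in Y$ and $L_\pm f\in\cS$ imply $f\in\cS$. Since $Q>0$, the operator $L_-$ is nonnegative and its kernel is spanned by $Q$. The forms of $L_\pm$ are coercive on $Y$ up to a term bounded on $L^2$. By compactness, they are coercive on any closed subspace of $Y$ on which they are positive definite.

\begin{lemma}\label{lemL}
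Let $Q$ be a stable profile and let $Q_\sharp=\zeta\cdot\nabla Q+\frac12(m+2+a)Q$. Let $Z$ be the real span of $iQ$, $\partial_jQ$, $Q_\sharp$ and $i\zeta_jQ$, $1\le j\le m$.

(1) $iLZ\subset Z$, $LiL=0$ on $Z$, and the form $\la iz,\tilde z\ra$ is nondegenerate on $Z$.

(2) If $0\ne f\in Y$ and $\la iz,f\ra=0$ for all $z\in Z$, then $\la Lf,f\ra>0$.

(3) For $g\in\cS$ with $\la iQ,g\ra=0$ there is $(q,\ell,\mu)\in\cS\times\R^m\times\R$, depending linearly and continuously on $g$, such that
\[
Lq+(\ell\cdot\zeta-\mu)Q=g,\qquad\la Q,q\ra=0 .
\]
If $g$ is even, then $\ell=0$.
\end{lemma}

\begin{proof}
\underline{Part (1).} We have $L_-Q=0$, $L_+\partial_jQ=0$ and $L_-(\zeta_jQ)=-\partial_jQ$. The function $\lambda^{(m+2+a)/2}Q(\lambda\zeta)$ solves the profile equation with $\lambda^2\mu_0$ in place of $\mu_0$, so that $L_+Q_\sharp=2\mu_0Q$. This gives the first two statements. By parity, the only nonzero entries of the form are, up to sign, $\la Q,Q_\sharp\ra=1+a/2$ and $\la\partial_jQ,\zeta_jQ\ra=-1/2$.

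\underline{Part (2).} Taking $z=iQ$ gives $\Re f\perp Q$. Hence $\la Lf,f\ra\ge0$, and equality forces $f\in Z$. In that case $f=0$ by part (1).

\underline{Part (3).} We invert $L_-$ on $Q^\perp$ to obtain $\Im q$. We choose $\ell$ so that $\Re g-\ell\cdot\zeta Q$ is orthogonal to the $\partial_jQ$. We then invert the compression of $L_+$ to $\{Q,\partial_jQ\}^\perp$ to obtain $\Re q$, and $\mu$ accounts for the component along $Q$. Continuity in $\cS$ follows from the closed graph theorem.
\end{proof}

From here to the end of Section 5 we assume (H1)--(H3). The next lemma isolates the leading part of $\Phi$ near $\Gamma$.

\begin{lemma}\label{lemPhi}
For small $\eta,h\in T^\perp$ one has $\Phi(y_0+\eta,y_0+\eta-h)=w(h)+F(\eta,h)$, where for all $\alpha$ and $j$
\begin{equation}\label{Fest}
|\partial_\eta^\alpha(h\cdot\nabla_h)^jF(\eta,h)|\le C_{\alpha j}\,(|\eta|+|h|)^{(1+a-|\alpha|)_+}.
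\end{equation}
\end{lemma}

\begin{proof}
For $|\theta|\le\pi$ let $z=(\theta,h)$, and put
\[
x=y_0+\eta-R_\theta(y_0+\eta-h),\qquad x_1=h-\theta T_\eta,\qquad T_\eta=B(y_0+\eta).
\]
The map $(\theta,\eta)\mapsto R_\theta(y_0+\eta)$ parametrizes a tubular neighborhood of $\Gamma$. Hence $|x|$ and $|x_1|$ are comparable to $|z|$. Moreover $x-x_1$ is smooth and vanishes to second order at $z=0$. By Taylor's formula and the homogeneity of $W$,
\begin{equation}\label{Hest}
|\partial_\eta^\alpha\partial_h^\beta\big(W(x)-W(x_1)\big)|\le C|z|^{a-|\beta|}.
\end{equation}
Let $w_\eta$ be defined by (\ref{w}) with $T_\eta$ in place of $T$. The integral $(2\pi)^{-1}\int_{-\pi}^\pi W(x_1)\,d\theta$ differs from $w_\eta(h)$ by a smooth function of $(\eta,h)$. Integrating (\ref{Hest}) over $\theta$, we obtain
\[
\Phi(y_0+\eta,y_0+\eta-h)=w_\eta(h)+G(\eta,h),\qquad
|\partial_\eta^\alpha\partial_h^\beta G|\le C\big(1+|h|^{1+a-|\beta|}\big).
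\]
In particular $\nabla G$ is H\"older continuous with exponent $a$.

Now $G(\eta,0)=P(y_0+\eta)+\nu|y_0+\eta|^2-\Phi_0$. Thus $G(0,0)=0$, and $\nabla_\eta G(0,0)=0$ by (H2). The symmetry of $\Phi$ gives
\[
G(h,h)-G(0,-h)=w(h)-w_h(h)=O(|h|^{1+a}),
\]
so that $\nabla_hG(0,0)=0$ as well. Hence $G$ satisfies (\ref{Fest}). So does $w_\eta(h)-w(h)$, which is smooth in $\eta$, vanishes at $\eta=0$ and is homogeneous of degree $a$ in $h$.
\end{proof}

We fix $\delta_0$ so small that Lemma \ref{lemPhi} and the tubular coordinates are valid for $|\eta|,|h|\le4\delta_0$. We put $d(y)=\operatorname{dist}(y,\Gamma)$ and $\omega=d^a+d^2$. For all $y$, and for $d(\tilde y)\le\delta_0$, we have
\begin{equation}\label{Phib}
|\Phi(y,\tilde y)|\le C\big(\omega(y)+\omega(\tilde y)\big),\qquad
\Phi(y,\tilde y)\ge C^{-1}d(y)^a-Cd(y)^2-C\omega(\tilde y).
\end{equation}
For $d(y)\le2\delta_0$ this follows from Lemma \ref{lemPhi} and $w(h)\ge C^{-1}|h|^a$. Otherwise $|\Phi|\le Cd(y)^2$.

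In the tube, the volume element on invariant functions is $J(\eta)\,d\eta$ with $J$ smooth and positive. The isometry $v\mapsto J^{1/2}v(y_0+\cdot)$ transforms $-\Delta$ into
\begin{equation}\label{lap}
-\Delta_\eta+\sum_{j,l}\partial_j\,g_{jl}(\eta)\,\partial_l+g_0(\eta),
\end{equation}
with smooth real coefficients, $g_{jl}=g_{lj}$ and $g_{jl}(0)=0$. We extend $F$, $g_{jl}$ and $g_0$ to the whole space by smooth cut-offs equal to $1$ for $|\eta|,|h|\le2\delta_0$. This preserves (\ref{Fest}).

\section{The asymptotic form of the solution}

In this section we solve (\ref{V}) up to a rapidly decreasing error. A smooth function $f$ of large $s$, with values in $\R$, $\R^m$ or $\cS(\R^m)$, belongs to $S^\lambda$ if $s^{j-\lambda}\partial_s^jf$ is bounded for every $j$. From $\partial_s=A^{-a/(2+a)}\dot A\,A\partial_A$ we obtain
\[
b^{\pm1}\in S^{\mp p},\qquad\beta:=b'/b\in S^{-1},\qquad k:=\beta'-\beta^2\in S^{-2}.
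\]

Let $\chi$ be a smooth cut-off supported in $|\eta|<\delta_0$ and equal to $1$ near $0$. Given $c(s)\in\R^m$, we associate with $\phi\in\cS(\R^m)$ the invariant function $\cT\phi$, supported in the tube, defined by
\begin{equation}\label{T}
(\cT\phi)(y_0+b\zeta)=\chi(b\zeta)\big(b^mJ(b\zeta)\big)^{-1/2}\exp\big(i\beta|\zeta|^2/2+ic'\cdot\zeta\big)\,\phi(\zeta-c).
\end{equation}
We substitute $v=\cT\phi$ in (\ref{V}), use Lemma \ref{lemPhi} and (\ref{lap}), and omit $\chi$ for the moment. With
\begin{equation}\label{mu}
\tilde\mu=\mu+\tfrac12|c'|^2+c\cdot c''+\tfrac12k|c|^2,
\end{equation}
the equation becomes $\cE=0$, where
\begin{equation}\label{E}
\cE=-i\partial_s\phi-\tfrac12\Delta\phi+(w\star|\phi|^2)\phi+\big(\tfrac12k|\zeta|^2+(c''+kc)\cdot\zeta-\mu\big)\phi+\cR(\phi,c),
\end{equation}
\[
\cR(\phi,c)=\frac12\Big(\sum_{j,l}D_j\,g_{jl}(\eta)D_l+b^2g_0(\eta)\Big)\phi
+\Big(\int b^{-a}F(\eta,bh)\,|\phi(\zeta-h)|^2dh\Big)\phi .
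\]
Here $\eta=b(\zeta+c)$ and $D=\nabla+i\beta(\zeta+c)+ic'$.

By (\ref{Fest}) and $g_{jl}(0)=0$, the coefficients $g_{jl}(\eta)$, $b^2g_0(\eta)$ and $b^{-a}F(\eta,bh)$ are bounded by $b$ times a polynomial in $|\zeta|$, $|c|$, $|h|$. The same is true after applying any number of the operators $\partial_\zeta$, $\partial_c$ and $b\partial_b$. Hence, for $\phi,c\in S^0$ and $\phi_1,c_1\in S^{-\lambda}$ with $\lambda\ge0$,
\begin{equation}\label{Rest}
\cR(\phi,c)\in S^{-p},\qquad\cR(\phi+\phi_1,c+c_1)-\cR(\phi,c)\in S^{-p-\lambda}.
\end{equation}

\begin{proposition}\label{approx}
Let $\kappa=\frac12\min(1,p-2)$. There exist $\phi,c,\mu$ such that
\begin{equation}\label{class}
\|\phi\|=1,\qquad\phi-Q\in S^{-2},\qquad\mu-\mu_0\in S^{-2},\qquad c\in S^{-\kappa/2},
\end{equation}
and such that $v_*=\cT\phi/\|\cT\phi\|$ solves (\ref{V}), with $\tilde\mu$ given by (\ref{mu}), up to an error which is $O(s^{-\infty})$ in $\cS(\R^n)$.
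\end{proposition}

\begin{proof}
We construct successively triples satisfying (\ref{class}) with $\cE\in S^{-\lambda}$, for $\lambda=2+j\kappa$, $j=0,1,\dots$. For $j=0$ we take $(Q,0,\mu_0)$, for which $\cE=\frac12k|\zeta|^2Q+\cR(Q,0)$.

Suppose that step $j$ has been reached. All terms in (\ref{E}) but the first are symmetric operators applied to $\phi$. Hence $\la i\phi,\cE\ra=-\frac12\partial_s\|\phi\|^2=0$, and $\la iQ,\cE\ra\in S^{-\lambda-2}$. We put
\[
g=\tfrac12k|\zeta|^2Q\quad\text{if }j=0,\qquad g=\cE-\la iQ,\cE\ra\,iQ\quad\text{if }j\ge1 .
\]
In both cases $\la iQ,g\ra=0$ and $\cE-g\in S^{-\lambda-\kappa}$. Lemma \ref{lemL}, part (3), provides $q,\ell,\mu_1\in S^{-\lambda}$ with
\[
Lq+(\ell\cdot\zeta-\mu_1)Q=-g,\qquad\la Q,q\ra=0 .
\]

We next solve $c_1''+kc_1=\ell$. If $j=0$, then $\ell=0$ and we take $c_1=0$. If $j\ge1$, we write the equation as $(b^{-2}(bc_1)')'=b^{-1}\ell$. An element of $S^\sigma$ with $\sigma\ne-1$ has a primitive in $S^{\sigma+1}$. Increasing the orders slightly to avoid the value $-1$, we obtain a solution $c_1\in S^{2-\lambda+\kappa/2}\subset S^{-\kappa/2}$.

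The new triple is $\big((\phi+q)/\|\phi+q\|,\ c+c_1,\ \mu+\mu_1\big)$. Here
\[
\|\phi+q\|^2-1=2\la\phi-Q,q\ra+\|q\|^2\in S^{-\lambda-2}.
\]
By (\ref{Rest}), $\cR$ changes by an element of $S^{2-p-\lambda+\kappa/2}\subset S^{-\lambda-\kappa}$. The rest of $\cE$ changes by $Lq+(\ell\cdot\zeta-\mu_1)Q$ modulo $S^{-\lambda-1}$. The new error is therefore in $S^{-\lambda-\kappa}$.

The orders of the successive corrections tend to $-\infty$. We sum them asymptotically by Borel's lemma and normalize $\phi$. This gives a triple satisfying (\ref{class}) with $\cE\in S^{-\infty}$. Finally $(1-\chi(b(\zeta+c)))\phi\in S^{-\infty}$. Restoring $\chi$ and normalizing therefore produce errors which are $O(s^{-\infty})$ in $\cS$.
\end{proof}

\section{The linearized equation for $v$}

In this section we prove a polynomial bound for the flow of (\ref{V}) linearized at $v_*$. All functions on $\R^n$ are invariant and $s$ is large. The linearized operator
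\[
\cL r=\big(-\tfrac12b^2\Delta+b^{-a}\Phi[|v_*|^2]-\tilde\mu\big)r+2b^{-a}\Phi[\Re\bar v_*r]\,v_*
\]
is symmetric for the real scalar product. We use the time dependent norm
\[
\|r\|_X^2=b^2\|\nabla r\|^2+\int\varpi|r|^2dy,\qquad\varpi=1+b^{-a}\omega .
\]
For $z\in Z$ independent of $s$, we put $\cD z=(i\partial_s-\cL)\cT z+\cT Lz$. We denote by $|\cdot|$ the $L^2$ norm on the finite dimensional space $Z+iZ$.

\begin{lemma}\label{lemlin}
(1) $|\la\cL r,\tilde r\ra|+s|\la\cL'r,\tilde r\ra|\le C\|r\|_X\|\tilde r\|_X$.

(2) $\|\cT z\|_X+s^2\|\cD z\|_X\le C|z|$ for $z\in Z$.

(3) There is a constant $M$ such that
\[
\cF(r):=\la\cL r,r\ra+Mb^{-a}\|d\,r\|^2\ge C^{-1}\|r\|_X^2
\]
whenever $\la i\cT z,r\ra=0$ for all $z\in Z$.
\end{lemma}

\begin{proof}
\underline{Part (1).} In the tube, $\varpi(y_0+b\zeta)\le C\la\zeta\ra^a$. By (\ref{T}) and (\ref{class}),
\[
\|\varpi v_*\|+s\|\varpi\,\partial_sv_*\|\le C .
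\]
By (\ref{Phib}), $b^{-a}|\Phi(y,\tilde y)|\le C\varpi(y)\varpi(\tilde y)$ for $\tilde y$ in the support of $v_*$. The result follows from these bounds, $\beta\in S^{-1}$ and $\tilde\mu\in S^0$. They also show that the last term of $\cL$ is uniformly bounded on $L^2$.

\underline{Part (2).} The operator $\cT$ maps bounded sets of $\cS$ into bounded sets of $X$, uniformly in $s$. We repeat the computation leading to (\ref{E}) for the linearized equation. It gives $(i\partial_s-\cL)\cT z=-\cT(Lz+e)$, up to an error $O(s^{-\infty})$ in $\cS$ due to $\chi$. Each term of $e$ contains one of the factors $\phi-Q$, $\mu-\mu_0$, $k$, $c''+kc$, or one of the coefficients of $\cR$. Hence $e\in S^{-2}$.

\underline{Part (3).} By (\ref{Phib}), for $M$ large,
\[
U:=b^{-a}\big(\Phi[|v_*|^2]+Md^2\big)\ge C^{-1}\varpi-C .
\]
Therefore $\cF(r)\ge C^{-1}\|r\|_X^2-C\|r\|^2$. If the statement fails, there are $s_j\to\infty$ and $r_j$ satisfying the orthogonality conditions at time $s_j$, with $\|r_j\|_X=1$ and $\limsup\cF(r_j)\le0$. Then $\|r_j\|$ is bounded from below.

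Let $f_j(\zeta)=(b^mJ(0))^{1/2}r_j(y_0+b\zeta)$ for $|b\zeta|<\delta_0$, and $f_j=0$ elsewhere. The mass of $r_j$ in $\{d\ge Rb\}$ is at most $R^{-a}$. Along a subsequence, $f_j$ thus converges strongly in $L^2$ and weakly in $H^1_{loc}$ to some $f\in Y$, with $\|f\|=\lim\|r_j\|>0$. Since $\beta,c,c'\to0$, we have $\la iz,f\ra=0$ for all $z\in Z$.

By Lemma \ref{lemPhi}, $U(y_0+b\zeta)\to w\star Q^2$ locally uniformly. Moreover $U\ge0$ in $\{d\ge Rb\}$ for large $R$. The contribution of the last term of $\cL$ converges, by Lemma \ref{lemPhi} and the decay of $\phi$. By lower semicontinuity, $\la Lf,f\ra\le\liminf\cF(r_j)\le0$. This contradicts Lemma \ref{lemL}, part (2).
\end{proof}

\begin{proposition}\label{lin}
There are constants $s_0$, $C$, $K$ with the following property. Let $s_0\le s_1\le s_2$, and let $r\in\mathcal C^1([s_1,s_2],\cS)$ solve $i\partial_sr=\cL r+g$ with $r(s_2)=0$. Then
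\begin{equation}\label{linest}
\|r(s)\|_X\le Cs\int_s^{s_2}(\sigma/s)^K\|g(\sigma)\|_X\,d\sigma,\qquad s_1\le s\le s_2 .
\end{equation}
\end{proposition}

\begin{proof}
On $Z$ we have $\la i\cT z,\cT\tilde z\ra=\la iz,\tilde z\ra+O(s^{-\infty})$. By Lemma \ref{lemL}, part (1), there is a unique decomposition
\[
r=\cT z+\rho,\qquad z(s)\in Z,\qquad\la i\cT\tilde z,\rho\ra=0\ \text{ for all }\tilde z\in Z .
\]
We put $z_1=z'+iLz$, which lies in $Z$. The equation becomes
\begin{equation}\label{rho}
i\partial_s\rho=\cL\rho+\tilde g,\qquad\tilde g=g-\cD z-i\cT z_1 .
\end{equation}

We first estimate $z_1$. We differentiate the orthogonality conditions and use the symmetry of $\cL$. Since $L\tilde z\in iZ$, we have $\la\cT L\tilde z,\rho\ra=0$, and we obtain
\[
\la\cT\tilde z,\tilde g\ra=\la\cD\tilde z,\rho\ra\qquad\text{for all }\tilde z\in Z .
\]
By nondegeneracy and Lemma \ref{lemlin}, part (2), it follows that
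\begin{equation}\label{z1}
|z_1|+\|\tilde g\|_X\le Cs^{-2}\big(|z|+\|\rho\|\big)+C\|g\|_X .
\end{equation}

We next estimate $\cF(\rho)$. Since $\la\cL\rho,i\cL\rho\ra=0$, the equation (\ref{rho}) gives
\[
\partial_s\cF(\rho)=\la\cL'\rho,\rho\ra-2\la\cL\rho,i\tilde g\ra-a\beta Mb^{-a}\|d\,\rho\|^2-2Mb^{-a}\la d^2\rho,i\cL\rho+i\tilde g\ra .
\]
The real potentials do not contribute to $b^{-a}\la d^2\rho,i\cL\rho\ra$. The Laplacian contributes at most $Cb^{2-a}\|d\,\rho\|\|\nabla\rho\|\le Cb^{1-a/2}\|\rho\|_X^2$. The last term of $\cL$ contributes at most $Cb^{-a}\|d^2\varpi v_*\|\|\rho\|^2\le Cb^{2-a}\|\rho\|^2$. Since $p>2$, we have $b^{1-a/2}\le C/s$. With Lemma \ref{lemlin}, part (1), this yields
\begin{equation}\label{Fprime}
|\partial_s\cF(\rho)|\le C\big(s^{-1}\|\rho\|_X+\|\tilde g\|_X\big)\|\rho\|_X .
\end{equation}

Finally let $N^2=s^{-2}|z|^2+|Lz|^2+\cF(\rho)$. We have $z'=z_1-iLz$ and $(Lz)'=Lz_1$. By (\ref{z1}), (\ref{Fprime}) and Lemma \ref{lemlin}, part (3),
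\[
|\partial_sN^2|\le2Ks^{-1}N^2+C\|g\|_XN .
\]
Since $N(s_2)=0$ and $\|r\|_X\le CsN$, Gronwall's lemma gives (\ref{linest}).
\end{proof}

\section{The nonlinear Cauchy problem at infinite time}

In this section we obtain an exact solution. Let $u_*$ be associated with $v_*$ by (\ref{lens}) and (\ref{phase}). Its seminorms in $\cS$ grow at most polynomially in $t$, and it solves (\ref{H}) up to an error $O(t^{-\infty})$ in $\cS$.

\begin{proposition}\label{exact}
Let $n\ge2$, $0<\gamma<1$, and let $W$ be a kernel of order $\gamma$ satisfying (H1)--(H3). Then (\ref{H}) has a solution $u\in\mathcal C(\R,\cS)$ such that $u-u_*=O(t^{-\infty})$ in $\cS$ as $t\to+\infty$. It has the properties (1)--(3) of Proposition \ref{main}.
\end{proposition}

\begin{proof}
Let $t_j\to\infty$ and let $s_j$ be the corresponding values of $s$. Let $u_j$ be the global solution of (\ref{H}) with $u_j(t_j)=u_*(t_j)$. It is invariant and has unit norm. Let $v_j$ and $\vartheta_j$ correspond to $u_j$ by (\ref{lens}) and (\ref{phase}), with $\vartheta_j(s_j)=\vartheta_*(s_j)$. All estimates below hold for $s\le s_j$, uniformly in $j$.

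\underline{Estimate in $X$.} The function $r=v_j-v_*$ vanishes at $s_j$ and solves $i\partial_sr=\cL r+g$ with
\[
g=b^{-a}\Phi[|r|^2]\,v_*+b^{-a}\Phi\big[|v_j|^2-|v_*|^2\big]\,r+O(s^{-\infty}).
\]
The part $\nu|y|^2/2$ of $\Phi$ is bounded on the support of the first term. It drops out of the second one, because $\|v_j\|=\|v_*\|$. The norms of $X$ and $\Sigma$ are equivalent up to powers of $s$. Hence (\ref{tame}) gives, for some fixed $K_1\ge0$,
\[
\|g\|_X\le Cs^{K_1}\|r\|_X^2+O(s^{-\infty})\qquad\text{as long as }\|r\|_X\le1 .
\]
Let $l\ge K+K_1+3$. If $\|r\|_X\le C_1s^{-l}$ on an interval ending at $s_j$, then (\ref{linest}) gives there
\[
\|r\|_X\le C_2s^{2+K_1-2l}\le C_2s^{-l-1},
\]
with $C_2$ depending only on $C_1$ and $l$. For one such $l$, a continuity argument gives $\|r\|_X\le s^{-l}$ on $[s_0,s_j]$, with $s_0$ large but independent of $j$. Iterating, we obtain $\|r\|_X=O(s^{-\infty})$. By (\ref{phase}), $\vartheta_j-\vartheta_*=O(s^{-\infty})$. Thus $\varrho=u_j-u_*$ is $O(t^{-\infty})$ in $\Sigma$.

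\underline{Higher norms.} With $V_j=W\star|u_j|^2$ and $V_*=W\star|u_*|^2$, we have
\[
i\partial_t\varrho=\big(-\tfrac12\Delta+V_j\big)\varrho+(V_j-V_*)u_*+O(t^{-\infty}),\qquad\varrho(t_j)=0,
\]
where $V_j-V_*=2W\star\Re\bar u_*\varrho+W\star|\varrho|^2$. Suppose that $\varrho=O(t^{-\infty})$ in $H^{l-1}$ for some $l\ge2$. By (\ref{tame}), $V_j-V_*$ is $O(t^{-\infty})$ in $W^{l-1,\infty}$ and is bounded by $Ct^C\|\varrho\|_{H^l}$ in $W^{l,\infty}$. The latter norm of $W\star|\varrho|^2$ is $O(t^{-\infty})\|\varrho\|_{H^l}$. Since $\nabla W\in L^1+L^\infty$, the derivatives of order $l$ of $W\star\Re\bar u_*\varrho$ are $O(t^{-\infty})$ in $L^2+L^\infty$. The energy estimate therefore gives
\[
\big|\partial_t\|\varrho\|_{H^l}\big|\le O(t^{-\infty})\big(1+\|\varrho\|_{H^l}\big).
\]
By induction, $\varrho=O(t^{-\infty})$ in every $H^l$. Next,
\[
\big|\partial_t\|\la x\ra^l\partial^\alpha\varrho\|\big|\le C\|\la x\ra^{l-1}\nabla\partial^\alpha\varrho\|+Ct^C\sum_{|\tilde\alpha|<|\alpha|}\|\la x\ra^l\partial^{\tilde\alpha}\varrho\|+O(t^{-\infty}).
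\]
Induction on $l$, and for fixed $l$ on $|\alpha|$, gives $\varrho=O(t^{-\infty})$ in $\cS$.

At a fixed large time the $u_j$ are thus bounded in $\cS$, and a subsequence converges in $\cS$. Let $u$ be the solution with the limiting data. By continuous dependence, $u-u_*=O(t^{-\infty})$ in $\cS$.

\underline{Asymptotic properties.} Property (3) and the first statement of (1) follow from (\ref{lens}), (\ref{T}) and (\ref{class}), since $A\sim t$ and $Ab=A^{1/(3-\gamma)}$. Furthermore $\|\nabla v_*\|\le C/b$, so that
\[
\|(x/t+i\nabla)u(t)\|\le C(Ab)^{-1}+C|A/t-\dot A|+O(t^{-\infty})\to0 .
\]
The operator $\exp(\xi\cdot\nabla)$ equals $\exp(i\xi\cdot x/t)\exp(-i\xi\cdot(x/t+i\nabla))$, up to a scalar factor tending to $1$. The two densities in (1) therefore have the same limiting characteristic function, which proves (1).

To prove (2), we split the integrals according to whether $x/t$, respectively $y$, lies in a thin neighborhood of $\Gamma$. Inside it the norm of $f$ is arbitrarily small. Outside it the norm of $u$, respectively $\hat u$, tends to zero by (1).
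\end{proof}

\section{Construction of the kernels}

In this section we show that (H1)--(H3) are compatible with (\ref{close}). The main point is the stability of the profile, which we reduce to a problem in one dimension. All functions in $Y$ are now real. For $\|f\|=1$ we put
\[
E_w(f)=\frac12\|\nabla f\|^2+\frac12\int(w\star f^2)f^2 .
\]
We extend this and the similar functionals below to $f\ne0$ as homogeneous functions of degree zero.

For even $f$, the inequality $|\zeta-\tilde\zeta|^a+|\zeta+\tilde\zeta|^a\ge|2\zeta|^a$ shows that $E_w(f)$ controls $\|f\|_Y$ on the unit sphere. Hence $E_w$ has a minimizer among even functions, which can be chosen positive and is then a profile.

At a profile, $D^2E_w(Q)(f,f)=2\la L_+f,f\ra$ for $f\perp Q$. The $m+1$ functions $Q$ and $\partial_jQ$ lie in the kernel of $D^2E_w(Q)$. Consequently
\begin{equation}\label{crit}
\begin{gathered}
Q\text{ is stable if and only if }D^2E_w(Q)\text{ is coercive}\\
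\text{on some closed subspace of codimension }m+1\text{ of }Y.
\end{gathered}
\end{equation}

\begin{lemma}\label{oneD}
Let $m=1$ and $w=|\zeta|^a$. The minimum $e_0$ of $E_w$ on $Y\setminus\{0\}$ is attained at a profile, and every profile attaining it is stable.
\end{lemma}

\begin{proof}
The first statement follows by symmetric decreasing rearrangement. Let $Q$ be such a profile and let $f\in\mathcal C_0^\infty$ be orthogonal to $Q$. We put $\xi=-2Q^{-2}\int_{-\infty}^xQf$, which is in $\mathcal C_0^\infty$. For small $\tau$ we define $X_\tau$ and $Q_\tau$ by
\[
\partial_xX_\tau=(1-\tau\xi_x)^{-1},\qquad Q_\tau\circ X_\tau=Q\,(1-\tau\xi_x)^{1/2},
\]
with $X_\tau(x)=x$ near $-\infty$. Then $\|Q_\tau\|=1$, and $\partial_\tau Q_\tau=f$ at $\tau=0$. A change of variables gives
\[
E_w(Q_\tau)=\frac18\int Q^{-2}\big|\partial_x\big(Q^2(1-\tau\xi_x)\big)\big|^2
+\iint_{x<y}Q(x)^2Q(y)^2\Big(\int_x^y\frac1{1-\tau\xi_x}\Big)^a dx\,dy .
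\]
The first term is convex in $\tau$. At $\tau=0$, the second derivative of the last power is
\[
2a(y-x)^{a-1}\int_x^y\xi_x^2-a(1-a)(y-x)^{a-2}\Big(\int_x^y\xi_x\Big)^2\ge a(1+a)(y-x)^{a-1}\int_x^y\xi_x^2 .
\]
Hence $\int_{-R}^R\xi_x^2\le C_R\la L_+f,f\ra$ for every $R$. By density, this holds for all $f\in Y$ orthogonal to $Q$. If $\la L_+f,f\ra=0$, then $\xi$ is constant and $f=-\xi\,\partial_xQ$.
\end{proof}

\begin{lemma}\label{multi}
(1) The set of admissible $w$ having a stable profile is open for uniform convergence on the unit sphere.

(2) Let $m\ge2$. Let $w_1$ be even, homogeneous of degree $a$ and smooth away from $0$, with $w_1(1,0,\dots,0)>0$. Then for some $M>0$ the function $w_1+M\sum_{j\ge2}|\zeta_j|^a$ is admissible and has a stable profile.
\end{lemma}

\begin{proof}
\underline{Part (1).} The functional $E_w(f)$ is smooth in $(w,f)$. A stable profile is a nondegenerate critical point on the unit sphere of even functions, since the $\partial_jQ$ are odd. By the implicit function theorem it persists, together with $\mu_0$, under small changes of $w$. The lowest eigenvalue of $-\frac12\Delta+w\star Q^2$ is simple and isolated, so that the perturbed $Q$ is still the positive ground state. The criterion (\ref{crit}) is an open condition.

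\underline{Part (2).} By a dilation we may assume that $w_1(1,0,\dots,0)=1$. We write $\zeta=(\zeta_1,\zeta_\perp)$. Since $w_1$ is H\"older continuous, $|w_1(\zeta)-|\zeta_1|^a|\le C|\zeta_\perp|^a$. This gives admissibility for large $M$. We put $M=\sigma^{-2-a}$ and rescale $\zeta_\perp$ by $\sigma$. The functional becomes
\[
E=E_1+\sigma^{-2}E_\perp+E_r,\qquad E_\perp=\sum_{j\ge2}E_j,
\]
where on the unit sphere
\[
E_j(f)=\frac12\|\partial_jf\|^2+\frac12\int(|\zeta_j|^a\star f^2)f^2 .
\]
The remainder $E_r$ is the quartic term with kernel $w_1(\zeta_1,\sigma\zeta_\perp)-|\zeta_1|^a=O(\sigma^a|\zeta_\perp|^a)$.

Let $Y_\perp$ be the space of functions on $\R^m$ with norm $\|f\|+\|\nabla_\perp f\|+\||\zeta_\perp|^{a/2}f\|$. The derivatives of $E_\perp$ and of $\sigma^{-a}E_r$ are bounded, uniformly in $\sigma$, on bounded subsets of $Y_\perp$ where $\|f\|\ge1/2$. Replacing $f$ by the square root of the $j$-th marginal of $f^2$ shows that $E_j\ge e_0$.

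Let $Q$ be a profile minimizing $E$ among even functions. We show that $Q$ is stable along a sequence $\sigma\to0$.

\emph{The limit.} We compare $Q$ with a product of one dimensional minimizers and use $|E_r|\le C\sigma^aE_\perp$. This gives $E_j(Q)\to e_0$ for all $j$. Along a subsequence, $Q$ therefore converges in $L^2$ and weakly in $Y$ to a minimizer $Q^0$ of $E^0=E_1+E_\perp$. The kinetic and potential parts of $E^0$ converge separately. For $w^0=\sum|\zeta_j|^a$ we have
\[
|w^0(\zeta-\tilde\zeta)-w^0(\zeta)-w^0(\tilde\zeta)|\le C|\zeta|^{a/2}|\tilde\zeta|^{a/2}.
\]
It follows that $\int w^0Q^2\to\int w^0(Q^0)^2$, so that $Q\to Q^0$ strongly in $Y$.

The function $Q^0$ is the ground state of a separable Schr\"odinger operator. Hence $Q^0=\prod Q_j(\zeta_j)$, where the $Q_j$ are minimizing profiles as in Lemma \ref{oneD}. We denote their operators by $L_{j\pm}$. Let $f\perp Q^0$, and decompose $f=f_j(\zeta_j)\prod_{l\ne j}Q_l+\tilde f_j$ by orthogonal projection in the variables $\zeta_l$, $l\ne j$. Then $f_j\perp Q_j$ and
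\[
\tfrac12D^2E_j(Q^0)(f,f)=\la L_{j+}f_j,f_j\ra+\la L_{j-}\tilde f_j,\tilde f_j\ra\ge0 .
\]
By Lemma \ref{oneD}, equality holds only if $(f-\alpha_j\partial_jQ^0)/Q^0$ is independent of $\zeta_j$ for some constant $\alpha_j$. If this happens for all $j$, then $f=\sum\alpha_j\partial_jQ^0$. Thus $Q^0$ is a stable profile for $w^0$. In the same way $Q_\perp=\prod_{j\ge2}Q_j$ is a stable profile in the variables $\zeta_\perp$, with operators $L_{\perp\pm}$.

\emph{The rate of convergence in $\zeta_\perp$.} We write $Q=Q_\parallel+q$, where $Q_\parallel=g(\zeta_1)Q_\perp$ and $\int Q_\perp q\,d\zeta_\perp=0$. Both terms are even, and $Q_\parallel\to Q^0$, $q\to0$ in $Y_\perp$. We further write $q=Q_1(\zeta_1)q_0(\zeta_\perp)+q_1$ with $\int Q_1q_1\,d\zeta_1=0$. Then $q_0$ is even, and both $q_0$ and $q_1(\zeta_1,\cdot)$ are orthogonal to $Q_\perp$. Therefore
\[
\tfrac12D^2E_\perp(Q^0)(q,q)=\la L_{\perp+}q_0,q_0\ra+\la L_{\perp-}q_1,q_1\ra\ge C^{-1}\|q\|_{Y_\perp}^2 .
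\]
Since $Q_\parallel$ minimizes $E_\perp$, Taylor's formula gives, for small $\sigma$,
\[
E_\perp(Q)-E_\perp(Q_\parallel)\ge C^{-1}\|q\|_{Y_\perp}^2 .
\]
On the other hand $\|g\|^2=1-\|q\|^2$, $g^2\le\int Q^2d\zeta_\perp$ and $\|\partial_1g\|\le\|\partial_1Q\|$. Hence
\[
E_1(Q_\parallel)\le\|g\|^{-4}E_1(Q)\le E_1(Q)+C\|q\|^2 .
\]
Finally $|E_r(Q)-E_r(Q_\parallel)|\le C\sigma^a\|q\|_{Y_\perp}$. The inequality $E(Q)\le E(Q_\parallel)$ now yields $\|q\|_{Y_\perp}\le C\sigma^{2+a}$.

\emph{The Hessian.} Since $D^2E_\perp(Q_\parallel)\ge0$, the last estimate implies $\sigma^{-2}D^2E_\perp(Q)\ge-C\sigma^a$ as forms on $Y$. Therefore
\[
D^2E(Q)\ge D^2E^0(Q)-C\sigma^a\ge D^2E^0(Q^0)-o(1).
\]
By (\ref{crit}), $Q$ is stable for small $\sigma$ in the subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Proposition \ref{exact}, it suffices to find a kernel satisfying (\ref{close}) and (H1)--(H3). We write $\R^n=\mathbb C^2\times\R^{n-4}$ and take
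\[
R_\theta(z_1,z_2,\tilde x)=(e^{i\theta}z_1,e^{2i\theta}z_2,\tilde x).
\]
For $y=(z_1,z_2,\tilde x)$ we have
\begin{equation}\label{chord}
y-R_\theta y=-2\sin(\theta/2)\,R_{\theta/2}\big(iz_1,\,2i\cos(\theta/2)z_2,\,0\big).
\end{equation}

\underline{The curve.} For the kernel $|x|^{-\gamma}$, the function $P$ is
\[
P_0(y)=\frac1{2\pi}\int_0^{2\pi}\big(4|z_1|^2\sin^2(\theta/2)+4|z_2|^2\sin^2\theta\big)^{-\gamma/2}d\theta .
\]
On $|z_1|^2+|z_2|^2=1$, this is a continuous strictly convex function of $|z_1|^2\in[0,1]$, with equal values at the two ends. It therefore has an interior minimum, attained at some $y_0=(r_1,r_2,0)$ with $r_1,r_2>0$. At that point $\nabla P_0$ is parallel to $y_0$.

We have $T=(ir_1,2ir_2,0)$. We choose an orthonormal basis $e_1,\dots,e_m$ of $T^\perp$ such that $e_1$ and $e_2$ are positive multiples of $-BT=(r_1,4r_2,0)$ and of $(-2ir_2,ir_1,0)$ respectively. By (\ref{chord}) and $-R_\pi(z_1,z_2,0)=(z_1,-z_2,0)$, the chords of $\Gamma$ lie in the cone
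\[
\mathcal K=\{\lambda R_\theta(ir_1,2i\tau r_2,0):\ \lambda,\theta\in\R,\ 0\le\tau\le1\}.
\]
If $W=|x|^{-\gamma}$ in a conic neighborhood of $\mathcal K\setminus\{0\}$, then $P=P_0$ near $y_0$ by (\ref{chord}), and (H2) holds. We make two invariant perturbations supported away from $\mathcal K$.

\underline{Confinement along $e_1$.} The invariant quadratic form $q(x)=r_1^2|z_2|^2-4r_2^2|z_1|^2$ is nonpositive on $\mathcal K$. Moreover $q(e_1+\theta T)=q(e_1)>0$ for all $\theta$. Let $0\le\psi\le1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We put
\[
W_1(x)=|x|^{-\gamma}\Big(1+\frac\varepsilon2\,\psi\big(q(x)/(\delta_1|x|^2)\big)\Big)
\]
and let $w_1$ be associated with $W_1$ by (\ref{w}). Since $\int|e_1+\theta T|^{-\gamma}d\theta=\infty$, Fatou's lemma gives $w_1(e_1)\to+\infty$ as $\delta_1\to0$. We fix $\delta_1$ so that $w_1(e_1)>0$, and then $M$ as in Lemma \ref{multi}, part (2).

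\underline{Confinement in the other directions.} Let $\Pi$ be the span of $e_2,\dots,e_m$, and let $\eta_\perp$ be the projection of $\eta$ on $\Pi$. The vectors $T$ and $BT$ span a complement of $\Pi$, and $R_\theta T\ne\pm T$ for $0<\theta<2\pi$. Hence
\[
x=\lambda R_\theta(T+\xi),\qquad\lambda\ne0,\quad\theta\in\R/2\pi\mathbb Z,\quad\xi\in\Pi\text{ small},
\]
defines coordinates in a conic neighborhood of the orbits of $\pm T$. In that neighborhood, the points of $\mathcal K$ have $\xi$ on the closed half line $\R^-e_2$.

Let $\Omega\in\mathcal C_0^\infty(\Pi)$ be nonnegative and vanish near that half line. For small $\delta$ we put
\[
W_2(x)=\delta^a|\lambda|^{-\gamma}\,\Omega(\xi/\delta)
\]
in the conic neighborhood, and $W_2=0$ elsewhere. This is an invariant kernel of order $\gamma$. It vanishes near $\mathcal K\setminus\{0\}$ and satisfies $0\le W_2\le C\delta^a|x|^{-\gamma}$.

To compute the associated function $w_2$ for $|\eta|=1$, we put $\theta=\tau/\delta$ in (\ref{w}). The region $|\tau|\le\tau_0$ contributes at most $C\tau_0^a$. For $|\tau|\ge\tau_0$, the point $T+\delta\eta/\tau$ has coordinates $\lambda=1+O(\delta/|\tau|)$ and $\xi=\delta\eta_\perp/\tau+O(\delta^2/\tau^2)$. The integrand vanishes for large $|\tau|$, because $\Omega=0$ near $0$. Therefore, uniformly for $|\eta|=1$,
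\begin{equation}\label{w2}
w_2(\eta)\to\frac1{2\pi}\int_\R|\tau|^{-\gamma}\,\Omega(\eta_\perp/\tau)\,d\tau\qquad\text{as }\delta\to0 .
\end{equation}

We take $\Omega(\xi)=\psi_0(|\xi|)\,\Omega_0(\xi/|\xi|)$, with $0\le\psi_0\in\mathcal C_0^\infty(0,\infty)$ suitably normalized. The limit in (\ref{w2}) is then
\[
|\eta_\perp|^a\big(\Omega_0(\eta_\perp/|\eta_\perp|)+\Omega_0(-\eta_\perp/|\eta_\perp|)\big).
\]
By a partition of unity, any smooth positive even function on the unit sphere of $\Pi$ can be written as $\Omega_0(\cdot)+\Omega_0(-\,\cdot)$ with $\Omega_0\ge0$ smooth and vanishing near $-e_2$. We can thus choose $\Omega_0$, and then $\delta$, so that $w_2$ is as close as we wish to $M\sum_{j\ge2}|\eta_j|^a$ on the unit sphere, and so that $W_2\le\frac\varepsilon2|x|^{-\gamma}$.

The kernel $W=W_1+W_2$ then satisfies (\ref{close}), (H1) and (H2). By Lemma \ref{multi} it also satisfies (H3).
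\end{proof}

\begin{remark}
For $n=2$ and $W=-|x|^{-\gamma}$, any circle centered at the origin satisfies (H1) and (H2), and $w$ is a positive multiple of $|\eta|^a$. By Lemma \ref{oneD} and Proposition \ref{exact}, the focusing equation of \cite{GV13} in the plane therefore has radial solutions concentrating on expanding rings, for all $0<\gamma<1$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $u(t,x)=t^{-n/2}e^{i|x|^2/2t}v(t,x/t)$, so that
\[
i\partial_tv=-\tfrac12t^{-2}\Delta v+t^{-\gamma}(W\star|v|^2)v .
\]
The pseudoconformal law \cite{Ca} reads
\[
\partial_t\Big(t^{\gamma-2}\|\nabla v\|^2+\int(W\star|v|^2)|v|^2\Big)=-(2-\gamma)\,t^{\gamma-3}\|\nabla v\|^2 .
\]
Since $W\ge0$ and $\gamma\ge1$, it gives $\int_1^\infty t^{-2}\|\nabla v\|^2dt<\infty$.

Let $\Theta_R(0)=\Theta_R'(0)=0$, with $\Theta_R''(\rho)=(1+\rho)^{-1}$ for $\rho\le R$ and $\Theta_R''=0$ otherwise. Then $\Theta_R'(|v|^2)v\in H^1$, and
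\[
\partial_t\int\Theta_R(|v|^2)=t^{-2}\int\Theta_R''(|v|^2)\,\nabla|v|^2\cdot\Im\bar v\nabla v\le2t^{-2}\|\nabla v\|^2 .
\]
At $t=1$ the integral is bounded uniformly in $R$ by Sobolev's inequality. Letting $R\to\infty$, we find that $\int|v|^2\log(1+|v|^2)$ is bounded for $t\ge1$. This implies uniform integrability.
\end{proof}

\end{document}
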